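\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\Dom}{\omega\cdot\partial_\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mL}{\mathcal L}
\newcommand{\mQ}{\mathcal Q}
\newcommand{\mO}{\mathcal O}
\newcommand{\mT}{\mathcal T}
\newcommand{\tp}{\mathtt p}
\newcommand{\tq}{\mathtt q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}
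\newcommand{\Id}{\mathrm{Id}}

\title{\textbf{Quasi-periodic gravity-capillary standing waves\\ at fixed surface tension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We construct small, $C^\infty$, linearly stable, time quasi-periodic standing waves of the two-dimensional gravity-capillary water waves system in infinite depth, at a fixed surface tension. The finite set of excited modes is arbitrary, and the surface tension may be any number outside a closed countable set of algebraic numbers. The amplitudes fill a set of density one at the origin. For suitably chosen modes, in any number, every positive surface tension is allowed.

\section{Introduction and main result}

We look for time quasi-periodic standing waves on an infinitely deep, two-dimensional, irrotational perfect fluid whose surface tension $\kappa>0$ is \emph{prescribed}. For unit gravity, the elevation $\eta$ and the trace $\psi$ of the velocity potential, functions of $x\in\T:=\R/2\pi\Z$, solve the Zakharov--Craig--Sulem system \cite{Za,CS}
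\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}
+\kappa\frac{\eta_{xx}}{(1+\eta_x^2)^{3/2}},
\end{equation}
where $G(\eta)$ is the Dirichlet--Neumann operator. The system is Hamiltonian, and reversible under $\rho(\eta,\psi):=(\eta,-\psi)$. Our phase space consists of the even functions with zero mean.

We call a function $U(\ph,x)$ on $\T^\nu\times\T$ \emph{standing} if it is real, even in $x$, and $U(-\ph)=\rho U(\ph)$. Given a set $S\subset\{1,2,\dots\}$ of $\nu\geq1$ tangential sites, the standing function
\begin{equation}\label{lin}
U_{\rm lin}:=\sum_{j\in S}\sqrt{\xi_j}\,\big(\cos\ph_j,\,-j^{-1}\om_j(\kappa)\sin\ph_j\big)\cos jx,
\qquad \om_j(\kappa):=\sqrt{j(1+\kappa j^2)},
\end{equation}
evaluated at $\ph_j=\om_j(\kappa)t$, solves the system linearized at rest.

Continuing these solutions is a small divisor problem. Time periodic pure gravity standing waves were found by Plotnikov--Toland \cite{PT} and Iooss--Plotnikov--Toland \cite{IPT}. For \eqref{WW}, Alazard--Baldi \cite{AB} treated $\nu=1$ for irrational $\kappa$ satisfying a Diophantine and a twist condition. Berti--Montalto \cite{BM} treated every $S$: for each small $\xi$ they obtain a linearly stable solution of finite Sobolev regularity, for $\kappa$ in a Borel set of asymptotically full measure which depends on $\xi$.

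Most later KAM results also select a physical parameter by a measure estimate. It is the depth in Baldi--Berti--Haus--Montalto \cite{BBHM} and in the three-dimensional work of Feola--Montalto--Terracina \cite{FMT}. It is the surface tension or the vorticity for the traveling waves of Berti--Franzoi--Maspero \cite{BFM1,BFM2}. Feola--Giuliani \cite{FG} use only the amplitudes, for pure gravity traveling waves with generic sites. The recent work of He--Xiao--Cao \cite{HXC} includes a branch at one fixed surface tension, but concerns steady, spatially quasi-periodic waves. To our knowledge, no earlier result gives quasi-periodic standing waves of \eqref{WW} with $\nu\ge2$ at any specified value of $\kappa$.

\begin{theorem}\label{main}\textbf{(KAM at fixed surface tension)}
Fix $S$ and an integer $\bar s\ge1$. There is a closed countable subset $E$ of $(0,\infty)$, made of algebraic numbers, with the following property. For every $\kappa\in(0,\infty)\setminus E$ there are $\e_0,C>0$ and, for $0<\e<\e_0$, a compact set $\mathcal C_\e\subset[\e^3,\e^2]^\nu$ with
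\[
\big|[0,\e^2]^\nu\setminus\mathcal C_\e\big|\le C\e^{2\nu+1},
\]
such that for each $\xi\in\mathcal C_\e$ the system \eqref{WW} has a linearly stable solution $U(\tilde\om t,x)$. The function $U\in C^\infty(\T^{\nu+1},\R^2)$ is standing, the vector $\tilde\om$ is Diophantine, and
\[
\|U-U_{\rm lin}\|_{H^{\bar s}(\T^{\nu+1})}+\max_{j\in S}|\tilde\om_j-\om_j(\kappa)|\le C\e^2 .
\]
If all the elements of $S$ are odd, then $E$ is bounded.
\end{theorem}

\begin{theorem}\label{every}\textbf{(Every surface tension)}
Fix $\bar s$ and a finite set $S$ of odd positive integers. There is $\kappa_*$ such that, for every $\kappa>0$ and every integer $m\geq 1$ with $\kappa m^2>\kappa_*$, the conclusion of Theorem \ref{main} holds at $\kappa$ for the sites $mS$, in the phase space of $2\pi/m$-periodic functions. In particular, for every $\kappa>0$ and every $\nu\ge1$, the system \eqref{WW} has smooth quasi-periodic standing waves with $\nu$ independent frequencies.
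\end{theorem}

Some remarks are in order.
\begin{enumerate}
\item \emph{The set of surface tensions.} As observed in \cite{BM}, Fubini's theorem turns the result of that paper into a statement on most amplitudes for most $\kappa$, without identifying these $\kappa$. Theorem \ref{main} covers an open set with countable complement, which contains every transcendental number. No Diophantine condition on $\kappa$ is needed, so the result also goes beyond \cite{AB} when $\nu=1$. Since $\kappa$ is fixed, the amplitudes are now restricted to a set of density one. We do not compute $E$, and we do not claim that solutions fail to exist for $\kappa\in E$.
\item \emph{Regularity.} The solutions are $C^\infty$ on a single set of amplitudes. The index $\bar s$ only specifies the norms in the estimates.
\item \emph{Linear stability.} For $1\le s\le\bar s$, each solution of the linearized equation in the phase space can be written as
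\begin{equation}\label{stab}
\begin{gathered}
h(t)=\theta(t)\cdot\pa_\ph U(\tilde\om t)+h^\flat(t),\\
\sup_{t\in\R}\big(|\dot\theta(t)|+\|h^\flat(t)\|_{H^s\times H^{s-1/2}}\big)\le C(\e)\|h(0)\|_{H^s\times H^{s-1/2}} .
\end{gathered}
\end{equation}
Thus, as in \cite{BM}, only the angles along the torus can drift.
\end{enumerate}

\subsection{Ideas of proof}

\begin{enumerate}
\item \emph{Twist.} The parameters are the amplitudes, as in Kuksin--P\"oschel \cite{KP} and in \cite{BBM2,FG}. We compute the frequency modulation explicitly. It changes the high frequencies at their leading order $j^{3/2}$, so the relevant determinant includes this asymptotic shift. We evaluate it in the pure gravity limit and, by a $2$-adic argument, in the pure capillary limit. Where it does not vanish, only finitely many exact resonances have to be excluded.
\item \emph{Reducibility at fixed regularity.} The conjugations of Section \ref{sec:lin} are variants of those of \cite{AB,BM}, continued down to smoothing remainders as in \cite{BBHM,BD}. The linear Birkhoff normal form follows the idea of \cite{BBM2}, and the KAM reducibility scheme that of \cite{BBM1}. Identifying the corrections of the eigenvalues a posteriori, instead of tracking them, is in the spirit of \cite{FG}. The use of the tangent vectors of the torus to build an approximate inverse goes back to Zehnder \cite{Ze}; see also \cite{BB2}.
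\item \emph{Quasi-locality in place of tame estimates.} We prove no tame estimate for the reduction, which may lose any finite number of derivatives of the torus. We show instead that the approximate inverse sends frequencies $\le N$ to frequencies $\le\Lambda N$, up to a fixed negative power of $N$. This suffices for a Newton scheme whose cut-offs grow very slowly, and it yields $C^\infty$ solutions. Off-diagonal decay of the inverse plays a related role in the multiscale method \cite{Bo,BB1}.
\end{enumerate}

\subsection{Notation}

We write $\la j\ra:=1+|j|$, and $|\cdot|$ is the $\ell^1$ norm of vectors. On $\T^{\nu+1}$ we use the anisotropic norms
\[
\|u\|_s^2:=\sum_{\ell,j}\la\ell,j\ra^{2s}|u_{\ell j}|^2,\qquad \la\ell,j\ra:=1+|\ell|+j^2 ,
\]
with $s\ge0$ an integer. The projector on $\la\ell,j\ra\le N$ is $\Pi_N$, and $\Pi_N^\bot:=\Id-\Pi_N$. We set $S^c:=\{0,1,2,\dots\}\setminus S$, $a_j:=\sqrt{\xi_j}$ and $\zeta_j:=a_je^{-\ii\ph_j}$. The \emph{Lipschitz norm} of a map on a metric space is its supremum plus its Lipschitz constant. Constants denoted by $C$ or $C_s$ never depend on $\e$ or on the step of an iteration.

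\section{Functional setting}

Rescaling $t$ and $\psi$ by $\sqrt\kappa$, we pass to the system with surface tension $1$ and gravity $g:=1/\kappa$. Its linear frequencies are
\[
\Om_j:=\sqrt{j(g+j^2)},\quad j\ge1,\qquad \bar\om:=(\Om_j)_{j\in S}.
\]
It is convenient to allow nonzero means. In infinite depth the means obey $\dot\eta_0=0$, $\dot\psi_0=-g\eta_0$ and do not affect the other modes \cite[Chapter 1]{BM}. We replace these two equations by $\dot\eta_0=\Om_0\psi_0$, $\dot\psi_0=-\Om_0\eta_0$, with $\Om_0\in[1,2]$ to be chosen, and call $X$ the resulting vector field. It is the direct product of the water waves system and an oscillator. Hence it suffices to prove existence and stability for $X$, and then to discard the means. We have to solve
\[
F(U,\om):=\Dom U-X(U)=0,\qquad\text{and we set}\quad \mL:=\Dom-dX(U).
\]

Let $\Om(D)$ and $\Gamma(D)$ be the even Fourier multipliers with $\Om(j)=\Om_j$ for $j\ge0$, $\Gamma(j)=(\Om_j/j)^{1/2}$ for $j\ge1$, and $\Gamma(0)=1$. In the variables
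\begin{equation}\label{T0}
(z,\bar z)=T_0^{-1}(\eta,\psi),\qquad z:=\Gamma(D)\eta+\ii\Gamma(D)^{-1}\psi ,
\end{equation}
the linear system is $\dot z=-\ii\Om(D)z$, and $\rho$ exchanges $z$ and $\bar z$. The cosine coefficients of $z$ and $\bar z$ are labeled by $(j,+)$ and $(j,-)$.

A family of operators $A(\ph)$ is \emph{reversible} if $\rho A(-\ph)\rho=-A(\ph)$, and \emph{reversibility preserving} if $\rho A(-\ph)\rho=A(\ph)$. In both terms we include that $A$ is real and commutes with $x\mapsto-x$. If $U$ is standing, $dX(U)$ is reversible, and reversibility preserving conjugations of $\mL$ keep this property. For a scalar operator we set $\bar Ah:=\overline{A\bar h}$.

\subsection{Regular maps}

We consider pairs $\tp=(U,\om-\bar\om)$, with $U$ smooth, real and even in $x$, and the norms $\|\tp\|_\sigma:=\|U\|_\sigma+|\om-\bar\om|$.

\begin{definition}\textbf{(Regular map)}
A map $f(\tp)$ with values in a Fr\'echet space is \emph{regular} if, for each of the defining seminorms $[\,\cdot\,]$ and each $k$, there is a ball $\{\|\tp\|_\sigma<\delta\}$ on which $f$ is $k$ times differentiable with respect to $[\,\cdot\,]$ and
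\[
\big[d^if(\tp)[\tp_1,\dots,\tp_i]\big]\le C\|\tp_1\|_\sigma\cdots\|\tp_i\|_\sigma,\qquad 0\le i\le k .
\]
\end{definition}

Continuous multilinear maps preserve regularity. This applies to products, adjoints and remainders of symbolic expansions in the spaces $OPS^r$ of pseudo-differential operators on $\T$ depending smoothly on $\ph$ \cite[Section 2.1]{BM}. Composition with smooth functions, and composition and inversion of diffeomorphisms $x\mapsto x+\beta(\ph,x)$ near the identity, also preserve regularity. Indeed, for $s$ large they are $C^k$ from $H^{s+k+1}$ to $H^s$.

In all these operations \emph{the index $\sigma$ depends only on $\nu$, $k$, the orders of the operators and the seminorm. It does not depend on $g$ or $\Om_0$.}

\begin{lemma}\label{DN}\textbf{(Dirichlet--Neumann operator)}
The maps $G(\eta)-|D|\in OPS^{-\infty}$ and $X(U)\in C^\infty$ are regular. There are $s_*=s_*(\nu)\ge\nu+1$ and $\delta>0$ such that, for $\|U\|_{s_*}\le\delta$, the first three derivatives of $X$ are bounded from $\|\cdot\|_{s_*}$ to $\|\cdot\|_0$, and
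\begin{equation}\label{tame}
\|dX(U)h\|_s\le C_s\big(\|h\|_{s+s_*}+\|U\|_{s+s_*}\|h\|_{s_*}\big)\qquad\text{for all }s .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert transform. By \cite[Lemmata 2.39, 2.40]{BM}, $G(\eta)=\pa_xP^{-1}\mathcal HP$. Here $Ph(x)=h(x+p(x))$, and $p$ is the small solution of $p=\mathcal H[\eta(\cdot+p)]$, which is smooth when $\eta$ is smooth and small in a fixed norm. The implicit function theorem, with $p\in H^s$ and $\eta\in H^{s+k+1}$, shows that $p$ is regular. By \cite[Lemma 2.36]{BM}, the operator $P^{-1}\mathcal HP-\mathcal H$ has the kernel
\begin{equation}\label{kernel}
-\frac1\pi\,\pa_y\log\frac{\sin\frac12(x-y+\tilde p(x)-\tilde p(y))}{\sin\frac12(x-y)},
\end{equation}
where $x+\tilde p(x)$ is the inverse of $x+p(x)$. This kernel is regular in $C^\infty$. All the claims except \eqref{tame} follow.

In the isotropic spaces $H^s(\T^{\nu+1})$, \eqref{tame} follows from the Moser estimates and from \cite[Lemma 2.41]{BM}. That lemma gives tame bounds with a fixed loss for $G(\eta)\psi$ and its derivative in $\eta$, for all large $s$, under smallness of $\eta$ in a fixed norm. Applied to functions independent of $\ph$, it gives the same bound in $H^{2s}_x$ for each $\ph$. We conclude because $\|u\|_s\simeq\|u\|_{H^s(\T^{\nu+1})}+\|u\|_{L^2_\ph H^{2s}_x}$.
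\end{proof}

\begin{definition}\label{defA}
A family of operators $A(\ph;\tp)$ is in $\mA^r$ if, for all $s\in\R$, $\alpha$ and $k$, there is a ball $\{\|\tp\|_\sigma<\delta\}$ on which
\[
\|\pa_\ph^\alpha d^kA[\tp_1,\dots,\tp_k]h\|_{H^s_x}\le C\|h\|_{H_x^{s+r+\frac32(|\alpha|+k)}}\prod_i\|\tp_i\|_\sigma ,\qquad h\in C^\infty(\T).
\]
It is in $\mA^r_{\rm loc}$ if, in addition, there is $\Lambda$ with the following property. For every $m$, on a suitable ball, the Fourier matrix entries $A_j^{j'}(\ph)$ and their first derivatives in $\tp$ are bounded by $C\la j\ra^{-m}$ whenever $|j|\ge\Lambda|j'|$.
\end{definition}

\begin{lemma}\label{classA}
We have $\mA^r\mA^{r'}\subset\mA^{r+r'}$, and likewise for $\mA_{\rm loc}$. Regular elements of $OPS^r$ are in $\mA^r_{\rm loc}$. The following operators and their inverses are in $\mA^0_{\rm loc}$:
\begin{itemize}
\item[(a)] $\mB h:=(1+\beta_x)^{1/2}h(x+\beta)$, where $\beta$ is real, regular and vanishes at $\tp=0$;
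\item[(b)] $e^{t\bG}$, uniformly for $|t|\le1$, where $\bG\in OPS^{1/2}$ and $\bG+\bG^*\in OPS^0$ are regular.
\end{itemize}
\end{lemma}

\begin{proof}
The first inclusion is the Leibniz rule. Consider $\sum_iA_j^iB_i^{j'}$ with $|j|\ge\Lambda_A\Lambda_B|j'|$. If $|j|\ge\Lambda_A|i|$, the first factor decays rapidly in $j$. Otherwise $|i|>|j|/\Lambda_A\ge\Lambda_B|j'|$, and the second factor decays rapidly in $i$. The other factor is polynomially bounded, which proves the second inclusion. The claim on $OPS^r$ is standard.

(a) Each derivative of $\mB$ is $\mB$ composed with a first order differential operator with regular coefficients. If $|\beta_x|\le\frac12$ and $|j|\ge3|j'|$, the phase $j'(x+\beta)-jx$ has derivative at least $|j|/2$ in modulus, and we integrate by parts. The inverse has the same form.

(b) The energy estimate bounds $e^{t\bG}$ on each $H^s_x$ in terms of finitely many seminorms (compare \cite[Appendix A]{BM}). Let $\pa$ denote a derivative in $\ph$ or $\tp$, or the commutator with $\pa_x$. Then $\pa e^{t\bG}=\int_0^te^{(t-t')\bG}(\pa\bG)e^{t'\bG}dt'$, so each $\pa$ costs half a derivative. In particular $|j-j'|^m$ times an entry, or times its derivative in $\tp$, is bounded by $C\la j'\ra^{(m+1)/2}$. We may therefore take $\Lambda=2$.
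\end{proof}

\subsection{Quasi-local operators}

\begin{definition}\textbf{(Quasi-local operator)}
Let $A$ act on functions of $(\ph,x)$ and depend on a parameter in a metric space. It is \emph{of type $(r,n)$ with constant $C$} if, for some $\Lambda\geq2$, both $A$ and its difference quotients in the parameter satisfy
\begin{equation}\label{type}
\|Ah\|_s\le C\|h\|_{s+r}\quad(0\le s\le n),\qquad
\|\Pi^\bot_{\Lambda N}A\Pi_Nh\|_n\le C\|h\|_0\quad(N\ge1).
\end{equation}
\end{definition}

For a matrix with Fourier coefficients $R_j^{j'}(\ell)$ in $\ph$, and a fixed exponent $\mathtt d$, we set
\[
|R|_s:=\sum_{\ell,j,j'}\la\ell\ra^s\la j\ra^{\mathtt d}\la j'\ra^{\mathtt d}\,|R_j^{j'}(\ell)|^{\rm Lip},
\]
where $|\cdot|^{\rm Lip}$ is the Lipschitz norm. This norm is submultiplicative, and $|RR'|_{s+b}\le C_b(|R|_{s+b}|R'|_s+|R|_s|R'|_{s+b})$.

\begin{lemma}\label{QL}
\begin{itemize}
\item[(i)] If $A$ and $B$ are of types $(r,n)$ and $(r',n)$, then $AB$ is of type $(r+r',n-r-r')$. The constants multiply, up to an absolute factor.
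\item[(ii)] For every $n$, an element of $\mA^{1/2}_{\rm loc}$ is of type $(1,n)$ on a suitable ball.
\item[(iii)] If $s,\mathtt d\ge2(n+\nu+1)$, then $R$ is of type $(0,n)$ with constant $C|R|_s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first bound is immediate. For the second, write
\[
\Pi^\bot_{\Lambda\Lambda'N}AB\Pi_N=(\Pi^\bot_{\Lambda\Lambda'N}A\Pi_{\Lambda'N})B\Pi_N+\Pi^\bot_{\Lambda\Lambda'N}A(\Pi^\bot_{\Lambda'N}B\Pi_N).
\]
The first term is bounded from $\|\cdot\|_0$ to $\|\cdot\|_{n-r'}$, because $\|B\Pi_Nh\|_0\le CN^{r'}\|h\|_0$. The second is bounded from $\|\cdot\|_0$ to $\|\cdot\|_{n-r}$. Difference quotients obey the product rule.

For (ii) and (iii), put $w:=\la\ell,j\ra$ and $w':=\la\ell',j'\ra$. There are $O(N^{\nu+1/2})$ indices with $w\le N$. By a Hilbert--Schmidt estimate, the second bound in \eqref{type} therefore holds if
\begin{equation}\label{crit}
|A_j^{j'}(\ell-\ell')|^{\rm Lip}\le Cw^{-n-\nu-1}\qquad\text{for }w>\Lambda' w' .
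\end{equation}

(ii) We have $\|u\|_s\simeq\sum_{|\alpha|\le s}\|\pa_\ph^\alpha u\|_{L^2_\ph H_x^{2(s-|\alpha|)}}$. The Leibniz rule gives the first bound in \eqref{type}, since $\frac12+\frac32\le2$. Take $\Lambda':=\max(2\Lambda^2,6)$. If $j^2\ge w/2$, then $|j|\ge\Lambda|j'|$ and \eqref{crit} holds by definition. Otherwise $|\ell-\ell'|\ge w/3$, and $m$ integrations by parts in $\ph$ give the bound $Cw^{-m}\la j'\ra^{2+3m/2}\le Cw^{1-m/4}$.

(iii) In general $w\le\la\ell-\ell'\ra\la j\ra^2w'$, and $w\le2\la\ell-\ell'\ra\la j\ra^2$ when $w>2w'$.
\end{proof}

\section{Twist and transversality}\label{sec:twist}

Let $\mathcal I$ be the set of nonzero pairs $(\ell,l)\in\Z^S\times\Z^{S^c}$ with $|l|\le2$. Put $\Om\cdot l:=\sum l_j\Om_j$ and $\la l\ra:=1+|\sum l_jj^{3/2}|$. We have $\Om_j=j^{3/2}+O(1)$ and $j^{3/2}-(j-1)^{3/2}\ge\sqrt j$. Hence, locally uniformly in $g\ge0$,
\begin{equation}\label{count}
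|\Om\cdot l|\ge\la l\ra-C,\qquad \#\{l:\la l\ra\le N\}\le CN^4 .
\end{equation}
We shall assume the finite order non-resonance condition
\[
({\rm NR}_L)\qquad \bar\om\cdot\ell+\Om\cdot l\ne0\quad\text{for all }(\ell,l)\in\mathcal I\text{ with }|\ell|\le L .
\]
By \eqref{count}, these divisors are then bounded away from zero.

Define the symmetric array
\begin{align}
Z_{jj}&:=-\frac{j\Om_j^2}{32}-\frac{9j^4}{128}-\frac{j\Om_j^4}{16}\Big(\frac2{\Om_{2j}^2}+\frac1{\Om_{2j}^2-4\Om_j^2}\Big),\label{Zjj}\\
Z_{jk}&:=-\frac{3j^2k^2}{32}+\frac{\Om_j^2}{16}\Big(k-j-(k+j)\Om_k^2\Sigma_{k+j}-(k-j)\Om_{k-j}^2\Sigma_{k-j}\Big),\quad 1\le j<k,\label{Zjk}
\end{align}
where
\[
\Sigma_n:=\sum_\pm\frac1{\Om_n^2-(\Om_k\pm\Om_j)^2}=\frac{2P_n}{P_n^2-4\Om_j^2\Om_k^2},\qquad P_n:=\Om_n^2-\Om_j^2-\Om_k^2 .
\]
Each $Z_{jk}$ is a rational function of $g$ with rational coefficients. We set
\[
b_j:=\frac{2j}{\Om_j}(Z_{jk})_{k\in S}\in\R^S\quad(j\ge1),\qquad b_0:=0 .
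\]

\begin{lemma}\label{Lind}\textbf{(Approximate solutions)}
Assume $({\rm NR}_L)$ and let $3\le n<L$.
\begin{itemize}
\item[(i)] There are a standing function $U^{[n]}$ and a real vector $\om^{[n]}$ such that $F(U^{[n]},\om^{[n]})$ vanishes to order $n+1$ at $a=0$ in every norm. The function $U^{[n]}$ is a polynomial of degree $\le n$ in $\zeta,\bar\zeta$, whose coefficients are trigonometric polynomials in $x$. It starts with $u_1:=\sum_{S}a_j(\cos\ph_j,-j^{-1}\Om_j\sin\ph_j)\cos jx$. The vector $\om^{[n]}$ is a polynomial in $\xi$, and
\[
\om^{[n]}_j=\Om_j+b_j\cdot\xi+O(|\xi|^2).
\]
Increasing $n$ changes $U^{[n]}$ and $\om^{[n]}$ only by terms of degree $\ge n$ in $a$.
\item[(ii)] For each $j\in S^c$ there is a polynomial $h_j(\zeta,\bar\zeta)$, with smooth complex coefficients, such that $T_0^{-1}h_j(0)$ is the basis vector $(j,+)$ and, at $(U^{[n]},\om^{[n]})$,
\[
\mL h_j=\ii(\Om_j+b_j\cdot\xi)h_j+O(|a|^3).
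\]
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The recursion.} We use the variables \eqref{T0} and solve degree by degree, with real coefficients. The Taylor coefficients of $X$ are purely imaginary by reversibility. They preserve trigonometric polynomials by translation invariance. On the monomial $\zeta^\alpha\bar\zeta^\beta$ of $z_j$, the operator $\bar\om\cdot\pa_\ph+\ii\Om_j$ acts as $\ii(\Om_j-\bar\om\cdot(\alpha-\beta))$. This vanishes only if $j\in S$ and $\alpha-\beta=e_j$. The monomial is then $\zeta_j\xi^\beta$, and we cancel it by adding a real multiple of $\xi^\beta$ to $\om_j$.

\emph{The first correction $\om^{(2)}$ of the frequency.} Let $H_k$ be the part of degree $k$ of the Hamiltonian divided by $\pi$, so that the cosine coefficients $\eta_j,\psi_j$ are canonical. The Taylor expansion of $G(\eta)$ (see \cite{CS} or \cite[Section 3]{AB}) gives
\begin{align*}
\pi H_3&=\frac12\int\eta\big(\psi_x^2-(|D|\psi)^2\big),\\
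\pi H_4&=\frac12\int\Big((\eta|D|\psi)\,|D|(\eta|D|\psi)-\eta^2(|D|\psi)(D^2\psi)\Big)-\frac18\int\eta_x^4 .
\end{align*}
With $v_j:=j\psi_j$ we get $H_3=-\frac12\sum_{j,k\ge1}v_jv_k\eta_{j+k}$. The monomials of $H_4$ which have even degree in every mode are
\[
-\sum_j\Big(\frac j8\eta_j^2v_j^2+\frac{3j^4}{32}\eta_j^4\Big)
+\sum_{j<k}\Big(\frac{k-j}4\eta_k^2v_j^2-\frac j2\eta_j\eta_kv_jv_k-\frac{3j^2k^2}8\eta_j^2\eta_k^2\Big).
\]
Let $J(\eta,\psi):=(\psi,-\eta)$ and $\mathcal K:=J^{-1}\bar\om\cdot\pa_\ph-\nabla^2H_2$. The terms $u_2,u_3$ of degree two and three solve
\[
\mathcal Ku_2=\nabla H_3(u_1),\qquad
\mathcal Ku_3+J^{-1}\om^{(2)}\cdot\pa_\ph u_1=\nabla H_4(u_1)+\nabla^2H_3(u_1)u_2 .
\]
The operator $\mathcal K$ is symmetric and annihilates $\pa_{a_j}u_1$. Pairing the second equation with this vector and averaging in $\ph$, we get
\begin{equation}\label{shift}
\frac{\Om_ja_j}j\,\om_j^{(2)}=\pa_{a_j}Z,\qquad
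Z:=\text{average of }\ H_4(u_1)+\tfrac12\nabla H_3(u_1)\cdot\mathcal K^{-1}\nabla H_3(u_1).
\end{equation}
Along $u_1$ we have $\eta_j=a_j\cos\ph_j$ and $v_j=-a_j\Om_j\sin\ph_j$. So $H_4$ contributes
\[
-\sum_j\Big(\frac{j\Om_j^2}{64}+\frac{9j^4}{256}\Big)\xi_j^2+\sum_{j<k}\Big(\frac{(k-j)\Om_j^2}{16}-\frac{3j^2k^2}{32}\Big)\xi_j\xi_k .
\]
The vector $\nabla H_3(u_1)$ is the sum of the terms $-v_j^2/2$ in the component $\eta_{2j}$, and, for $j<k$, of $-v_jv_k$ in the component $\eta_{k+j}$ and $-(k-j)v_j\eta_k$ in the component $\psi_{k-j}$. These terms have disjoint Fourier supports in $(\ph,x)$. Their mean squares are as follows:
\begin{itemize}
\item for the first, $\xi_j^2\Om_j^4/16$ at time frequency $0$ and $\xi_j^2\Om_j^4/32$ at frequency $2\Om_j$;
\item for the second, $\xi_j\xi_k\Om_j^2\Om_k^2/8$ at each frequency $\Om_k\pm\Om_j$;
\item for the third, $(k-j)^2\xi_j\xi_k\Om_j^2/8$ at each frequency $\Om_k\pm\Om_j$.
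\end{itemize}
On the mode $m$ at time frequency $\varsigma$, the $\eta\eta$ entry of $\mathcal K^{-1}$ is $-m/(\Om_m^2-\varsigma^2)$, and the $\psi\psi$ entry is $-m^{-1}\Om_m^2/(\Om_m^2-\varsigma^2)$. Adding up, $Z=\frac12\sum_{j,k\in S}Z_{jk}\xi_j\xi_k$. Then \eqref{shift} gives $\om_j^{(2)}=b_j\cdot\xi$.

\emph{Proof of (ii).} For $j=0$ take a constant $h_0$. For $j\ge1$, run the recursion up to degree three with the sites $S\cup\{j\}$, keeping only the monomials of degree $\le1$ in $(\zeta_j,\bar\zeta_j)$. Only divisors from $({\rm NR}_L)$ occur. The part of \eqref{shift} which is linear in $a_j$ gives the frequency $\Om_j+b_j\cdot\xi$. Take for $h_j$ the coefficient of $\zeta_j$, suitably normalized.
\end{proof}

As a check, $-128(g+4)(2-g)Z_{11}=136+66g+3g^2-8g^3$. With $g=1/\kappa$ this is the twist polynomial of \cite{AB}.

Set $\mathtt t:=(-3k^2/16)_{k\in S}$. Let $\mathcal M(g)$ be the matrix with rows $b_j/\Om_j-\mathtt t$, that is
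\[
\mathcal M_{jk}=\frac{2Z_{jk}}{g+j^2}+\frac{3k^2}{16},\qquad j,k\in S .
\]

\begin{lemma}\label{twist}\textbf{(Twist)}
For every $S$, the rational function $\det\mathcal M(g)$ is not identically zero. If all the elements of $S$ are odd, then $\det\mathcal M(0)\ne0$.
\end{lemma}

\begin{proof}
As $g\to\infty$, we have $g\Sigma_{k+j}\to0$ and $g\Sigma_{k-j}\to1/(k-j)$. Hence $Z_{jk}/g\to0$ for $j\ne k$, in agreement with the pure gravity normal form of \cite{DZ,CW}. Also $Z_{jj}/g\to-j^2/16$. So $\mathcal M_{jk}\to k^2(\frac3{16}-\frac18\delta_{jk})$, and
\[
\det\mathcal M(g)\to\Big(-\frac18\Big)^\nu\Big(1-\frac{3\nu}2\Big)\prod_{k\in S}k^2\ne0 .
\]

Now let $g=0$. For $j<k$, with $n=k+j$ and $m=k-j$, we have
\begin{equation}\label{Sigma0}
\Sigma_n=\frac{6n}{jk(9n^2-4jk)},\qquad \Sigma_m=-\frac{2(2j^2+3mk)}{jm^2(9k^2-4jm)} .
\end{equation}
Moreover $Z_{jj}=-17j^4/128$. Therefore $\mathcal M_{jk}(0)=2k^2\mathcal M'_{jk}$, where $\mathcal M'$ is symmetric, $\mathcal M'_{jj}=-5/128$ and, for $x=j/k<1$,
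\[
\mathcal M'_{jk}=\frac{x(1-x)}{16}-\frac38\,\frac{y^2}{(y-1)^2+8y^2}+\frac{(1-x)^2(2x^2-3x+3)}{8(9-4x+4x^2)},\qquad y:=\frac{1+x}2 .
\]
If $j$ and $k$ are odd, then $x$ and $y$ are $2$-adic integers, and $9-4x+4x^2$ is a unit. The valuation of $(y-1)^2+8y^2$ is at most $3$. Indeed it is $0$ for even $y$; for odd $y$, the second summand has valuation $3$, while that of the first is even or infinite. Thus $64\mathcal M'_{jk}$ is a $2$-adic integer. It follows that $128\mathcal M'\equiv\Id$ modulo $2$, so $\det\mathcal M'\ne0$.
\end{proof}

The second hypothesis of our KAM theorem is that, for some $c>0$,
\[
({\rm T})\qquad |\bar\om\cdot\ell+\Om\cdot l|+\Big|\sum_{j\in S}\ell_jb_j+\sum_{j\in S^c}l_jb_j\Big|\ge c(\la\ell\ra+\la l\ra)\quad\text{for all }(\ell,l)\in\mathcal I .
\]

\begin{proposition}\label{trans}\textbf{(Transversality)}
For each $L$ there is a closed countable subset $E'$ of $(0,\infty)$, made of algebraic numbers, such that every $g\in(0,\infty)\setminus E'$ satisfies $({\rm NR}_L)$ and $({\rm T})$ for some $\Om_0\in[1,2]$. If all the elements of $S$ are odd, $E'$ does not accumulate at $0$.
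\end{proposition}

\begin{proof}
Fix $j\in S$ and let $k\to\infty$, with $g\ge0$ bounded. Then $P_{k\pm j}=\pm3jk^2+O(k)$, so $k^2\Sigma_{k\pm j}\to\pm2/(3j)$. By \eqref{Zjk}, $Z_{jk}/k^2$ is analytic in $1/k$ near $0$, uniformly in $g$, with value $-3j^2/32$ at $0$. Thus
\begin{equation}\label{bas}
b_k=\Om_k\mathtt t+\sqrt k\,\beta(g)+O(1),
\end{equation}
with $\beta(g)\in\R^S$ locally bounded.

Let $\mathcal G$ be the set of $g\ge0$ at which $\det\mathcal M\ne0$ and no denominator of any $Z_{jk}$, $j\in S$, $k\ge1$, vanishes. By Lemma \ref{twist} and the above asymptotics, $[0,\infty)\setminus\mathcal G$ is a locally finite set of algebraic numbers. For odd sites $0\in\mathcal G$, by Lemma \ref{twist} and \eqref{Sigma0}.

Let $I\subset\mathcal G$ be a compact interval. Since $|\sum l_k\sqrt k|\le C\la l\ra^{1/3}$, \eqref{bas} gives, uniformly in $g\in I$ and $\Om_0\in[1,2]$,
\[
\sum_{j\in S}\ell_jb_j+\sum_{j\in S^c}l_jb_j=\mathcal M^T(\Om_j\ell_j)_{j\in S}+(\bar\om\cdot\ell+\Om\cdot l)\,\mathtt t+O(\la l\ra^{1/3}).
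\]
So the left side of (T) is at least $c|\ell|-C\la l\ra^{1/3}$. By \eqref{count} it is also at least $\la l\ra-C\la\ell\ra$. Combining the two bounds, we obtain (T) for $\la\ell\ra+\la l\ra\ge L_I$, with $L_I$ uniform on $I$. The remaining indices are finitely many, so (T) follows from $({\rm NR}_{L_I})$.

Choose $\Om_0$ outside the rational span of $\Om_1,\Om_2,\dots$. Then no divisor with $l_0\ne0$ vanishes. By \eqref{count}, only finitely many other divisors with $|\ell|\le\max(L,L_I)$ can vanish somewhere on $I$. Each is a nontrivial integer combination of the functions $\sqrt{j(g+j^2)}$. These functions are linearly independent, because their branch points $-j^2$ are distinct. The product of such a combination over all choices of signs is therefore a nonzero polynomial in $\Z[g]$. So the divisors in question vanish only on a finite set $E_I\subset I$ of algebraic numbers.

Cover $\mathcal G$ by a family of such intervals which is locally finite in $\mathcal G$. Let $E'$ consist of the positive numbers that lie outside $\mathcal G$ or in some $E_I$. This set has all the stated properties.
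\end{proof}

\section{Nash--Moser theorem and measure estimates}\label{sec:NM}

\begin{theorem}\label{KAM}\textbf{(Nash--Moser)}
There is $L=L(S,\bar s)$, independent of $g$ and $\Om_0$, such that $({\rm NR}_L)$ and $({\rm T})$ imply the conclusion of Theorem \ref{main} at $\kappa=1/g$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{every}]
Theorem \ref{main} follows from Theorem \ref{KAM} and Proposition \ref{trans}, with $E:=\{1/g:g\in E'\}$. If $(\eta,\psi)$ solves \eqref{WW} with surface tension $\kappa m^2$, then
\[
\big(m^{-1}\eta(\sqrt m\,t,mx),\ m^{-3/2}\psi(\sqrt m\,t,mx)\big)
\]
solves it with surface tension $\kappa$. Theorem \ref{every} follows, with $\kappa_*$ any upper bound for $E$.
\end{proof}

The rest of the paper proves Theorem \ref{KAM}. We fix
\[
\gamma:=\e^3,\qquad\tau:=\nu+5,\qquad\tau_1:=2\tau+1,\qquad r_*:=2\tau_1+4 .
\]
Given $\sigma$, let $\mQ$ be the set of triples $\tq=(a,W,\varpi)$, where $a\in[\e^{3/2},\e]^\nu$, $W$ is smooth and standing, $\varpi\in\R^\nu$, and $\|W\|_\sigma+|\varpi|\le\e^{14}$. Its metric is
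\[
{\rm dist}(\tq,\tq'):=\e^{-1}|a-a'|+\e^{-14}\big(\|W-W'\|_\sigma+|\varpi-\varpi'|\big).
\]
To $\tq$ we attach $U:=U^{[15]}+W$ and $\om:=\om^{[15]}+\varpi$. Sets of amplitudes carry the metric $\e^{-1}|a-a'|$. \emph{From now on, $O(\e^k)$ refers to the Lipschitz norm.} For instance $a^\alpha=O(\e^{|\alpha|})$, $W=O(\e^{14})$ and $1/a_j=O(\e^{-2})$.

Let $Y$ be the space of real sequences $x=(x_j)_{j\in S^c}$ with norm $\sup_{|l|\le2}|x\cdot l|/\la l\ra$. Bounded sequences and real symbols of order $3/2$ embed continuously in $Y$. Suppose that $\mu=\Om+O(\e^2)$ in $Y$. By \eqref{count} there is $C_0$ such that
\begin{equation}\label{large}
|\om\cdot\ell+\mu\cdot l|\ge\la l\ra/2\qquad\text{if }\la l\ra\ge C_0\la\ell\ra .
\end{equation}
The divisor has Lipschitz constant at most $C(\la\ell\ra+\la l\ra)$. Hence, on any set where $|\om\cdot\ell+\mu\cdot l|\ge\frac\gamma2\la\ell\ra^{-\tau}$,
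\begin{equation}\label{invdiv}
\big|(\om\cdot\ell+\mu\cdot l)^{-1}\big|^{\rm Lip}\le C\gamma^{-2}\la\ell\ra^{\tau_1}.
\end{equation}

The linear analysis is summarized in the next statement, proved in Sections \ref{sec:lin} and \ref{sec:diag}.

\begin{proposition}\label{AI}\textbf{(Approximate inverse)}
For every $n$ there is $\sigma\ge\max(\bar s,s_*)$, independent of $g$ and $\Om_0$, such that the following holds under $({\rm NR}_{24})$ and $({\rm T})$, for small $\e$.
\begin{itemize}
\item[(i)] There is a map $\mu:\mQ\to Y$ of the form
\begin{equation}\label{mu}
\mu=(\Om_j+b_j\cdot\xi)_{j\in S^c}+\mu_{\ge2}(\xi)+O(\e^8),
\end{equation}
where $\mu_{\ge2}$ is a fixed $Y$-valued polynomial vanishing to second order at $0$.
\item[(ii)] Let $\mQ^{\gamma'}$ be the set of $\tq$ such that $|\om\cdot\ell+\mu\cdot l|\ge\gamma'\la\ell\ra^{-\tau}$ for all $(\ell,l)\in\mathcal I$. On $\mQ^\gamma$ there is a linear map $f\mapsto(h,\theta,\hat\om)$ of type $(r_*,n)$, with constant $C\e^{-14}$ and with $\Lambda$ independent of $\e$. Here $\theta$ depends only on $\ph$, and $\hat\om$ is constant. If $f$ is real, even in $x$, and $f(-\ph)=-\rho f(\ph)$, then $h$ is standing, $\hat\om\in\R^\nu$, and
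\begin{equation}\label{approx}
\mL h+\hat\om\cdot\pa_\ph U=f+\theta\cdot\pa_\ph F(U,\om).
\end{equation}
\item[(iii)] If $\tq\in\mQ^\gamma$ and $F(U,\om)=0$, then $U(\om t)$ is linearly stable.
\end{itemize}
\end{proposition}

\begin{lemma}\label{meas}\textbf{(Measure estimate)}
Let $\xi\mapsto(a,W(\xi),\varpi(\xi))\in\mQ$ be defined on a compact set $\mO\subset[\e^3,\e^2]^\nu$, with $(W,\varpi)$ of Lipschitz norm at most $\e^{14}$. Let $N\geq1$. The set of $\xi\in\mO$ such that
\[
|\om\cdot\ell+\mu\cdot l|<2\gamma\la\ell\ra^{-\tau}\quad\text{for some }(\ell,l)\in\mathcal I\text{ with }\la\ell\ra\ge N
\]
has measure at most $C\e^{2\nu+1}/N$.
\end{lemma}

\begin{proof}
Fix $(\ell,l)$ and put $k:=\la\ell\ra+\la l\ra$. We have $\e^{-1}|a-a'|\le\e^{-5/2}|\xi-\xi'|$. By \eqref{mu} and Lemma \ref{Lind}, the divisor equals
\[
\bar\om\cdot\ell+\Om\cdot l+\Big(\sum\ell_jb_j+\sum l_jb_j\Big)\cdot\xi
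\]
plus a function whose supremum, and whose Euclidean Lipschitz constant in $\xi$, are at most $C\e^2k$. If $|\bar\om\cdot\ell+\Om\cdot l|\ge ck/2$, the resonant set is empty. Otherwise, by (T), the difference quotients of the divisor along one coordinate direction are at least $ck/(4\nu)$ in modulus. By Fubini's theorem the resonant set then has measure at most $C\e^{2\nu-2}\gamma\la\ell\ra^{-\tau}$. By \eqref{large} and \eqref{count}, only $O(\la\ell\ra^4)$ values of $l$ contribute for each $\ell$. Summing over $\ell$ gives the claim.
\end{proof}

For $l=0$ this proof does not use $\mu$. We shall need that case in Lemma \ref{BNF}, before \eqref{mu} is established.

\section{The linearized operator}\label{sec:lin}

\subsection{Reduction to a Fourier multiplier}

This step involves no small divisors.

\begin{proposition}\label{reg}
For every $M$ there is $T(\ph;\tp)$, with $T^{\pm1}\in\mA^{1/4}_{\rm loc}$, such that
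\begin{equation}\label{Lreg}
T^{-1}\mL T=\Dom+\ii\,{\rm diag}\big(\lambda(\ph,D),-\overline{\lambda(\ph,D)}\big)+R,\qquad R\in\mA^{-M}.
\end{equation}
Here $\lambda$ is an even multiplier, regular of order $3/2$, and ${\rm Im}\,\lambda$ is regular of order $0$. At $U=0$ we have $T=T_0$, $\lambda=\Om$ and $R=0$. The construction commutes with translations of $\ph$. If $U$ is standing, $T$ is reversibility preserving. Each $T(\ph)$ is an isomorphism from $(H^{s-1/4}_x)^2$ onto $H^s_x\times H^{s-1/2}_x$.
\end{proposition}

\begin{proof}
All the functions and pseudo-differential operators below are regular.

\emph{Step 1. Good unknown and arclength.} Let $B:=(G(\eta)\psi+\eta_x\psi_x)/(1+\eta_x^2)$, $V:=\psi_x-B\eta_x$ and $c:=(1+\eta_x^2)^{-3/2}$. By \cite[Section 6.1]{BM}, conjugation by $\left(\begin{smallmatrix}1&0\\B&1\end{smallmatrix}\right)$ turns $\mL$ into
\[
\Dom+\begin{pmatrix}\pa_xV&-G(\eta)\\ g+\Dom B+VB_x-\pa_xc\,\pa_x&V\pa_x\end{pmatrix}+OPS^{-\infty}.
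\]
The last term comes from our modification of the zero mode.

Let $\mathfrak l(\ph)$ be the $x$-average of $\sqrt{1+\eta_x^2}$. Define the odd function $\beta$ by $1+\beta_x=\sqrt{1+\eta_x^2}/\mathfrak l$, and conjugate by the unitary operator $\mB$ of Lemma \ref{classA}. By \eqref{kernel}, $\mB^{-1}\mathcal H\mB-\mathcal H$ is smoothing. Put $\mathfrak m:=\mathfrak l^{-3/2}$, and let $c_1$ be the function $1+\beta_x$ in the new variable. Since $c(1+\beta_x)^3=\mathfrak m^2$, we obtain
\[
\Dom+\begin{pmatrix}V_1\pa_x+c_2&-G_1\\E_1&V_1\pa_x+c_3\end{pmatrix}+OPS^{-\infty}.
\]
Here $V_1,c_2,c_3$ are real functions. The operators $G_1=c_1|D|+OPS^0$ and $E_1=\mathfrak m^2c_1^{-1}D^2+OPS^1$ are self-adjoint.

\emph{Step 2. Symmetrization.} Conjugate by ${\rm diag}(f\,\Gamma(D)^{-1},f^{-1}\Gamma(D))$, with $f:=(c_1/\mathfrak m)^{1/2}$. The diagonal entries become $V_1\pa_x+OPS^0$. The operators $G_1,E_1$ become
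\[
G_2=\Gamma f^{-1}G_1f^{-1}\Gamma,\qquad E_2=\Gamma^{-1}fE_1f\,\Gamma^{-1}.
\]
Both are self-adjoint and equal to $\mathfrak m\Om(D)+OPS^{1/2}$. Let $z$ be the first new unknown plus $\ii$ times the second. In the variables $(z,\bar z)$ the operator is
\begin{equation}\label{form}
\Dom+\begin{pmatrix}\ii P&\mathcal N\\ \bar{\mathcal N}&-\ii\bar P\end{pmatrix},\qquad P-\mathfrak m\Om(D)\in OPS^1,\quad P-P^*\in OPS^0 .
\end{equation}
Indeed $P=V_1D+\frac12(E_2+G_2)+OPS^0$ and $\mathcal N=\frac\ii2(E_2-G_2)+OPS^0\in OPS^{1/2}$.

The remaining conjugations are by flows $e^{\bG}$. With ${\rm ad}(A):=[A,\bG]$ we use
\[
e^{-\bG}Ae^{\bG}=\sum_{i=0}^k\frac{{\rm ad}^i(A)}{i!}+\int_0^1\frac{(1-t)^k}{k!}\,e^{-t\bG}{\rm ad}^{k+1}(A)\,e^{t\bG}dt .
\]
In both steps below, ${\rm ad}$ lowers orders by at least $1/2$. So for large $k$ the integral is in $\mA^{-M}$, by Lemma \ref{classA}. Terms in $\mA^{-M}$ stay in that class under later conjugations, and we omit them.

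\emph{Step 3. Block decoupling.} Suppose that $\mathcal N\in OPS^r$, with $r\le1/2$. Take
\[
\bG:=\begin{pmatrix}0&\Psi\\\bar\Psi&0\end{pmatrix},\qquad \Psi:=\frac\ii{2\mathfrak m}\,\mathcal N\,\Om(D)^{-1}\in OPS^{r-3/2}.
\]
Then $\mathcal N+\ii(P\Psi+\Psi\bar P)\in OPS^{r-1/2}$, and the other new off-diagonal terms have lower order. The diagonal changes by $OPS^{2r-3/2}\subset OPS^0$. Thus \eqref{form} persists, with $\mathcal N\in OPS^{r-1/2}$. After finitely many steps $\mathcal N\in\mA^{-M}$.

\emph{Step 4. Elimination of $x$.} Suppose that $P=\mathfrak m\Om(D)+d(\ph,D)+P_r$. Here $d$ is a multiplier of order $1$ with ${\rm Im}\,d$ of order $0$, and $P_r\in OPS^r$ with $r\in\{1,\frac12,0,\dots\}$. Initially $d=0$ and $r=1$.

Put $P':=(P_r+P_r^*)/2$ if $r>0$, and $P':=P_r$ otherwise. By \eqref{form}, $P_r-P'\in OPS^{r-1/2}$. Let $d'$ be the diagonal part of $P'$ in the exponential basis. Let $P''\in OPS^r$ be the operator with zero diagonal such that $[\pa_x,P'']=P'-d'$. Let $\chi(D)\in OPS^{-1/2}$ be the multiplier with $\chi(0)=0$ and $\chi(j)=1/\pa_j\sqrt{|j|(g+j^2)}$ otherwise. Take
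\[
\bG:={\rm diag}(\ii\Psi,-\ii\bar\Psi),\qquad \Psi:=-\frac1{2\mathfrak m}\big(P''\chi(D)+\chi(D)P''\big)\in OPS^{r-1/2}.
\]
Symbolic calculus gives $\ii[\mathfrak m\Om(D),\Psi]=-(P'-d')+OPS^{r-1}$. The terms $\Dom\Psi$ and $[P-\mathfrak m\Om(D),\Psi]$, and all the iterated commutators, have order at most $r-1/2$. So the new $P$ is $\mathfrak m\Om(D)+d+d'+OPS^{r-1/2}$.

If $r>0$, then $\Psi$ is self-adjoint and $d'$ is real. If $r\le0$, then $\Psi$ and all the changes have order $\le0$. In both cases Lemma \ref{classA} applies, and the conditions on $P-P^*$ and ${\rm Im}\,d$ persist. After finitely many steps we reach \eqref{Lreg}, with $\lambda=\mathfrak m\Om+d$.

\emph{Symmetries.} All the generators vanish at $U=0$ and commute with $x\mapsto-x$. If $U$ is standing, then $B$ is odd in $\ph$, while $\beta,f,\mathfrak m$ are even in $\ph$. Reversibility of \eqref{form} means $\bar P(-\ph)=P(\ph)$ and $\bar{\mathcal N}(-\ph)=-\mathcal N(\ph)$. In Step 3 this gives $\bar\Psi(-\ph)=\Psi(\ph)$. In Step 4 it gives $\bar\Psi(-\ph)=-\Psi(\ph)$, because $\chi$ is odd. So every factor of $T$ is reversibility preserving.
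\end{proof}

\subsection{Elimination of the time dependence}

Let $\mQ_0\subset\mQ$ be the set where $|\om\cdot\ell|\ge\gamma\la\ell\ra^{-\tau}$ for all $\ell\ne0$. We say that a quantity on $\mQ_0$ \emph{has an expansion} if it equals
\[
\sum_{|\alpha|<8}a^\alpha f_\alpha(\ph)+O(\e^8),
\]
where the $f_\alpha$ are trigonometric polynomials in $\ph$, independent of $\e$ and $\tq$. For matrices we use the norm $|\cdot|_s$.

From here to Lemma \ref{BNF} we perform a fixed number of operations. Each of them yields prescribed indices $(s,\mathtt d)$ if its input is controlled with sufficiently large indices. Thus, \emph{for any prescribed $(s,\mathtt d)$, the statements below hold once $M$, and then $\sigma$, are large enough}. These choices do not depend on $g$ or $\Om_0$.

\begin{lemma}\label{time}
On $\mQ_0$ there is a reversibility preserving multiplier $\Theta(\ph)$ such that $\hat T:=T\Theta$ satisfies
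\[
\mL_1:=\hat T^{-1}\mL\hat T=\Dom+\ii\,{\rm diag}(\pm\lambda_j)+R_1 .
\]
The operators $\Theta^{\pm1}$ are of type $(1,n)$, for any prescribed $n$, and are bounded on each $H^s_x$. The $\lambda_j$ are real, independent of $\ph$, and defined on all of $\mQ$. Up to $O(\e^{14})$ they are polynomials in $\xi$ with constant term $\Om_j$, and for $(\lambda_j)_{j\in S^c}$ this holds in $Y$. The matrix $R_1$ has an expansion, which is a polynomial in $\zeta,\bar\zeta$ without constant term.
\end{lemma}

\begin{proof}
Let $f(\tp)$ be a regular function of $\ph$ which commutes with translations of $\ph$. We claim that on $\mQ$
\begin{equation}\label{poly}
f=(\text{polynomial in }\zeta,\bar\zeta\text{ of degree}<14)+O(\e^{14}).
\end{equation}
Since $df$ and $d^2f$ are bounded, setting $W=0$ and $\varpi=0$ changes $f$ by $O(\e^{14})$. Now allow complex amplitudes $a_j$, with $\xi_j=|a_j|^2$, and apply Taylor's formula in $(a,\bar a)$. Rotating $a_j$ amounts to translating $\ph_j$. So the coefficient of $a^\alpha\bar a^\beta$ is a constant times $e^{-\ii(\alpha-\beta)\cdot\ph}$, which proves \eqref{poly}.

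Formula \eqref{poly} applies to the symbols $\lambda$ and ${\rm Im}\,\lambda$. It also applies to the entries of $R$. Their derivatives of total order $k$ in $(\ph,\tp)$ are bounded by $C(\la j\ra\la j'\ra)^{-M/2+3k/4}$, so \eqref{poly} holds for $R$ in $|\cdot|_s$.

Let $\lambda_j$ be the $\ph$-average of $\lambda(\ph,j)$. It is real by reversibility, and \eqref{poly} gives its stated form. Put
\[
\vartheta_j:=-(\Dom)^{-1}\big(\lambda(\cdot,j)-\lambda_j\big),\qquad \Theta:={\rm diag}\big(e^{\ii\vartheta_j},e^{-\ii\bar\vartheta_j}\big).
\]
For $0<|\ell|<14$, $({\rm NR}_{24})$ shows that $(\om\cdot\ell)^{-1}$ is a polynomial in $\xi$ plus $O(\e^{14})$. On the remainder in \eqref{poly} we use \eqref{invdiv} and $\e^{14}\gamma^{-2}=\e^8$. Hence $\la j\ra^{-3/2}\vartheta_j$ and ${\rm Im}\,\vartheta_j$ have expansions in any prescribed $C^k(\T^\nu)$, uniformly in $j$. These are polynomials in $\zeta,\bar\zeta$ without constant term.

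In particular $|\pa_\ph^\alpha e^{\ii t\vartheta_j}|\le C\la j\ra^{3|\alpha|/2}$ for $|t|\le1$, and difference quotients cost one more factor $\la j\ra^{3/2}$. So the proof of Lemma \ref{QL}(ii) applies to $\Theta^{\pm1}$. By Taylor's formula, $e^{\pm\ii\vartheta_j}$ has an expansion in $C^k(\T^\nu)$ with constants $O(\la j\ra^{3(k+9)/2})$. This growth is absorbed by the decay of $R$. Therefore $R_1=\Theta^{-1}R\Theta$ has the stated expansion.
\end{proof}

\subsection{The tangential directions}

For $j\in S$ set
\[
\mathbf n_j:=T_0^{-1}\pa_{a_j}u_1,\qquad \mathbf v_j^0:=\pa_{\ph_j}\mathbf n_j,\qquad \mathbf v_j:=a_j^{-1}\hat T^{-1}\pa_{\ph_j}U .
\]
The vectors $\mathbf v_j^0,\mathbf n_j$ form a rotating basis of the mode $j$. For $w$ supported on the modes $S^c$, define
\[
Q(\phi,y,w):=\sum_{j\in S}(\phi_j\mathbf v_j+y_j\mathbf n_j)+w,\qquad \mT:=\hat TQ .
\]
Let $Q_0$ be the same map with $\mathbf v_j^0$ in place of $\mathbf v_j$. These maps are reversibility preserving for the involution $(\phi,y,w)\mapsto(-\phi,y,\rho w)$.

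The coordinates $\phi_j,y_j$ are given the space index $j$ and the label $\epsilon:=e_j\in\Z^S$. The coordinates of $w$ have the label $\epsilon:=0$. We call an expansion of a matrix \emph{admissible} if $a^\alpha e^{\ii\ell\cdot\ph}$ occurs in an entry with labels $\epsilon,\epsilon'$ only when
\begin{equation}\label{adm}
\alpha\ne0,\qquad|\ell|\le3|\alpha|,\qquad\ell\equiv\alpha+\epsilon+\epsilon'\pmod 2 .
\end{equation}
Admissibility is preserved by products, and by multiplication by polynomials in $\xi$.

\begin{lemma}\label{tang}
On $\mQ_0$, in the splitting $\phi$, $(y,w)$, we have
\begin{equation}\label{tri}
\mT^{-1}\mL\mT=\begin{pmatrix}\Dom&R_2\\0&\mL'\end{pmatrix}+\mathcal E,\qquad
\mT\mathcal E(\phi,y,w)=\sum_{j\in S}\frac{\phi_j}{a_j}\,\pa_{\ph_j}F(U,\om).
\end{equation}
Here $\mL'=\Dom+\ii\bD(\lambda)+R_3$, where $\bD(\lambda)$ is zero on $y$ and equals $\pm\lambda_j$ on the coordinates $(j,\pm)$ of $w$. The matrices $R_2$, $R_3$ and $Q_0^{-1}Q-\Id$ have admissible expansions.
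\end{lemma}

\begin{proof}
The function $a_j^{-1}\pa_{\ph_j}U^{[15]}$ is a polynomial in $a$, and $a_j^{-1}\pa_{\ph_j}W=O(\e^{12})$. The proof of Lemma \ref{time} shows that $\hat T^{-1}$ is a polynomial in $\zeta,\bar\zeta$ plus $O(\e^8)$, as an operator losing finitely many derivatives. So $\mathbf v_j$ has an expansion in any prescribed Sobolev norm. Its constant term is $\mathbf v_j^0$, and its monomials satisfy $|\ell|\le|\alpha|+1$ and $\ell\equiv\alpha+e_j$.

Hence $K:=Q_0^{-1}Q-\Id$ has an admissible expansion, and $Q$ is invertible. Next,
\[
Q_0^{-1}\mL_1Q_0=\Dom+\ii\bD(\lambda)+R',
\]
with $\bD(\lambda)$ extended by zero on $\phi$. Here $R'$ is $Q_0^{-1}R_1Q_0$ plus constant entries $\pm(\om_j-\lambda_j)$ coupling $\phi_j$ and $y_j$. Thus $R'$ is admissible. Conjugation by $\Id+K$ replaces it by the admissible matrix
\[
(\Id+K)^{-1}\big(\Dom K+\ii[\bD(\lambda),K]+R'(\Id+K)\big).
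\]
We call $\mathcal E$ the part of this matrix formed by its $\phi$-columns. The column $\phi_j$ is $\mT^{-1}\mL(a_j^{-1}\pa_{\ph_j}U)$, and $\mL\pa_{\ph_j}U=\pa_{\ph_j}F$.
\end{proof}

\section{Diagonalization and approximate inverse}\label{sec:diag}

Let $R$ be a reversible matrix acting on $(y,w)$, and let $[R]$ be the $\ph$-average of its diagonal. The $yy$ block of $R$ is odd in $\ph$, so its average vanishes. Reality and reversibility give $[R]=\ii\bD(x)$ for a real sequence $x$. Consequently the \emph{homological equation}
\begin{equation}\label{hom}
\Dom\Psi+\ii[\bD(\mu),\Psi]+R=[R]
\end{equation}
only requires dividing entries of $R$ by $\ii(\om\cdot\ell+\mu\cdot l)$ with $(\ell,l)\in\mathcal I$. The solution $\Psi$ obtained in this way is reversibility preserving.

\begin{lemma}\label{BNF}\textbf{(Linear Birkhoff normal form)}
On $\mQ_0$ there is a reversibility preserving $\Phi_0$, with $|\Phi_0-\Id|_s\le C\e$, such that
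\[
\Phi_0^{-1}\mL'\Phi_0=\Dom+\ii\bD(\mu^0)+R^0,\qquad|R^0|_s\le C\e^8 .
\]
The sequence $\mu^0$ is defined on $\mQ$ and has the form \eqref{mu}.
\end{lemma}

\begin{proof}
Suppose that the admissible expansion of the remainder starts with a part $R^{(k)}$ of degree $k\le7$ in $a$. Solve \eqref{hom} for $R^{(k)}$, with $(\bar\om,\Om)$ in place of $(\om,\mu)$. The divisors are bounded below, by \eqref{adm} and $({\rm NR}_{24})$, and $\Psi$ is admissible.

Conjugate by $\Id+\Psi$ and move $[R^{(k)}]$ into the diagonal part. By \eqref{adm}, $[R^{(k)}]$ is a polynomial in $\xi$. The new remainder is admissible and starts at degree $k+1$, because the expansions of $\om-\bar\om$ and of the corrections to $\Om$ are polynomials in $\xi$ without constant term. The step lowers $\mathtt d$ by at most $2$. After seven steps we obtain the statement, except that the linear term of $\mu_j^0$ is $b_j'\cdot\xi$ for some $b_j'$ independent of $\e$.

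To identify $b_j'$, fix $j\in S^c$ and take $\tq=(a,0,0)\in\mQ_0$. Then $\mathcal E=O(\e^3)$. Let $k_j$ be $\Phi_0^{-1}$ applied to the $(y,w)$ part of $\mT^{-1}h_j$. It equals the basis vector $(j,+)$ up to $O(\e)$. By Lemma \ref{Lind}(ii) and \eqref{tri},
\[
\big(\Dom+\ii\bD(\mu^0)\big)k_j=\ii(\Om_j+b_j\cdot\xi)k_j+O(\e^3).
\]
Averaging the component $(j,+)$ gives $|(b_j'-b_j)\cdot\xi|\le C_j\e^3$. By the case $l=0$ of Lemma \ref{meas}, this holds on a subset of $[0,\e^2]^\nu$ whose relative measure tends to $1$. Hence $b_j'=b_j$.
\end{proof}

\begin{lemma}\label{red}\textbf{(Reducibility)}
There is $\mu$ as in \eqref{mu} and, on $\mQ^\gamma$, a reversibility preserving $\Phi$ such that
\[
\Phi^{-1}\mL'\Phi=\Dom+\ii\bD(\mu),\qquad|\Phi^{\pm1}-\Id|_s\le C\e .
\]
\end{lemma}

\begin{proof}
Put $b:=\tau_1+2$ and use Lemma \ref{BNF} with the index $s+b$. Let $\mathtt K\geq2$ be a large constant. Suppose that $\Dom+\ii\bD(\mu^k)+R^k$ is given on $\mQ_k$, with $\mu^k$ defined on $\mQ$. Let $\mQ_{k+1}\subset\mQ_k$ be the set where
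\[
|\om\cdot\ell+\mu^k\cdot l|\ge\tfrac\gamma2\la\ell\ra^{-\tau}\quad\text{for all }(\ell,l)\in\mathcal I\text{ with }\la\ell\ra\le\mathtt K^k .
\]
Split $R^k=R^k_\le+R^k_>$, where $R^k_\le$ contains the harmonics $\la\ell\ra\le\mathtt K^k$. On $\mQ_{k+1}$, solve \eqref{hom} for $\mu^k$ and $R^k_\le$. By \eqref{invdiv},
\[
|\Psi_k|_{s'}\le C\gamma^{-2}\mathtt K^{k\tau_1}|R^k|_{s'},\qquad s'\in\{s,s+b\}.
\]
Conjugation by $\Id+\Psi_k$ gives $\ii\bD(\mu^{k+1})=\ii\bD(\mu^k)+[R^k]$ and
\[
R^{k+1}=(\Id+\Psi_k)^{-1}\big(R^k_>+R^k\Psi_k-\Psi_k[R^k]\big).
\]
By McShane's theorem we extend each real function $\mu_j^{k+1}-\mu_j^k$ to $\mQ$ with the same Lipschitz norm.

Let $x_k:=\gamma^{-2}|R^k|_s$ and $y_k:=\gamma^{-2}|R^k|_{s+b}$, so that $x_0\le y_0\le C\e^2$. As long as $\mathtt K^{k\tau_1}x_k$ is small,
\[
x_{k+1}\le C_1\big(\mathtt K^{-kb}y_k+\mathtt K^{k\tau_1}x_k^2\big),\qquad y_{k+1}\le C_1y_k,
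\]
with $C_1\ge1$ independent of $\mathtt K$. Take $\mathtt K\ge C_1$ and $\delta:=2C_1\mathtt K^{\tau_1+1}y_0$. For small $\e$ we have $\delta^2\le y_0$, and induction gives
\[
y_k\le\mathtt K^ky_0,\qquad x_k\le\delta\,\mathtt K^{-k(\tau_1+1)} .
\]
Hence $\mu^k$ converges on $\mQ$ to some $\mu$, and $\sup_j|\mu_j-\mu_j^k|^{\rm Lip}\le C\e^8\mathtt K^{-k(\tau_1+1)}$. This gives \eqref{mu} and, by induction, $\mQ^\gamma\subset\mQ_k$ for all $k$. Finally $|\Psi_k|_s\le C\delta\mathtt K^{-k}$, so $\Phi:=\Phi_0\prod_k(\Id+\Psi_k)$ converges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{AI}]
Item (i) is contained in Lemma \ref{red}.

(ii) Write $\mT^{-1}f=(f_1,f')$ in the splitting \eqref{tri}, and define
\begin{gather*}
h':=\Phi\big(\Dom+\ii\bD(\mu)\big)^{-1}\Phi^{-1}f',\qquad \phi:=(\Dom)^{-1}(f_1-R_2h'),\\
h:=\mT(\phi,h'),\qquad\theta_j:=\phi_j/a_j,\qquad a_j\hat\om_j:=\text{average of }(f_1-R_2h')_j .
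\end{gather*}
The two inverses are defined to be zero on the averages of the $y$- and $\phi$-components. If $f$ has the stated symmetries, the $y$-component of $\Phi^{-1}f'$ is odd in $\ph$, so $\mL'h'=f'$. Moreover $h$ is standing and $\hat\om$ is real. Since $\hat\om\cdot\pa_\ph U=\mT((a_j\hat\om_j)_j,0,0)$, \eqref{approx} follows from \eqref{tri}.

Given any $n_1$, we choose $(s,\mathtt d)$, then $M$, then $\sigma$ large. By Lemmata \ref{QL} and \ref{time}--\ref{red}, the factors above are then of the following types:
\begin{itemize}
\item $T^{\pm1}$ and $\Theta^{\pm1}$ are of type $(1,n_1)$, with constant $C$;
\item $Q^{\pm1}$, $\Phi^{\pm1}$ and $R_2$ are of type $(0,n_1)$, with constant $C$;
\item the two diagonal inverses are of type $(\tau_1,n_1)$, with constant $C\gamma^{-2}$, by \eqref{invdiv}.
\end{itemize}
For $Q^{\pm1}$ we used that $Q_0^{\pm1}$ preserves $j$ and shifts $\ell$ by at most one. Take $n_1$ large in terms of $n$ and $r_*$. Lemma \ref{QL}(i) gives the type $(r_*,n)$, with constant $C\gamma^{-4}\e^{-2}=C\e^{-14}$.

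(iii) Now $\mathcal E=0$. The substitution $h(t)=\mT(\om t)\big(\phi,\Phi(\om t)(y,w)\big)$ turns the linearized equation into
\[
\dot y=0,\qquad\dot w=-\ii\bD(\mu)w,\qquad\dot\phi=-(R_2\Phi)(\om t)(y,w).
\]
The $\mu_j$ are real, so $|y|$ and all the Sobolev norms of $w$ are constant. We may assume $\mathtt d\ge\bar s+2$. Then the mapping property of $T$ in Proposition \ref{reg} gives \eqref{stab}.
\end{proof}

\section{The Nash--Moser iteration}

Apply Proposition \ref{AI} with $n:=s_*+16$. This fixes $\sigma$ and $\Lambda$. Set
\[
c_*:=14+2(r_*+s_*),\qquad A_0:=2c_*+4s_*+2\sigma+\tau+20,\qquad L:=A_0+1 .
\]
None of these three numbers depends on $g$ or $\Om_0$. Assume $({\rm NR}_L)$ and (T). In this section all norms are Lipschitz norms in the amplitudes.

\begin{lemma}\label{step}\textbf{(Iterative step)}
For each $A\ge A_0$ there is $N_*(A)$, independent of $\e$, with the following property. Let $N\ge\max(N_*(A),\e^{-1})$. Let $\xi\mapsto\tq(\xi)\in\mQ^\gamma$ be as in Lemma \ref{meas}, with
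\[
U=\Pi_NU,\qquad\|F(U,\om)\|_0\le N^{-A}.
\]
Put $N_+:=N^{1+1/(4A)}$. Then $N_+\ge4N$, and there are a standing $U_+=\Pi_{N_+}U_+$ and a real $\om_+$ such that
\begin{equation}\label{incr}
\|F(U_+,\om_+)\|_0\le N_+^{-A-1/4},\qquad\|U_+-U\|_s+|\om_+-\om|\le CN^{c_*+2s-A}\quad\text{for all }s .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta:=1/(8A)$ and $N':=N^{1+\delta}$. For large $N$ we have $N^\delta\ge\Lambda\ge2$, so $\Lambda N'\le N_+\le N^2$ and $N_+\geq4N$. Write $F:=F(U,\om)$. Apply Proposition \ref{AI} to $f:=-\Pi_{N'}F$, and set
\[
\hat h:=\Pi_{N_+}h,\qquad U_+:=U+\hat h,\qquad\om_+:=\om+\hat\om .
\]
Since $\e^{-1}\le N$, the two bounds in \eqref{type} give
\begin{equation}\label{hest}
\|h\|_0+\|\theta\|_{s_*}+|\hat\om|\le CN^{c_*-A},\qquad
\|\Pi_{N_+}^\bot h\|_{s_*}\le CN^{14+s_*-n-A}=CN^{-A-2}.
\end{equation}
The second estimate in \eqref{incr} follows. By \eqref{approx},
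\[
F(U_+,\om_+)=\Pi_{N'}^\bot F+\theta\cdot\pa_\ph F-\mL\Pi_{N_+}^\bot h
+\Big[\hat\om\cdot\pa_\ph\hat h-\big(X(U+\hat h)-X(U)-dX(U)\hat h\big)\Big].
\]
Because $U=\Pi_NU$, we have $\Pi_{N'}^\bot F=-\Pi_{N'}^\bot X(U)$. Integrating \eqref{tame} along segments bounds both $X(U)$ and its difference quotients. Thus
\[
\|\Pi_{N'}^\bot F\|_1\le C_s(N')^{1-s}N^{s+s_*}\le C_sN^{2+s_*-\delta s}\le C(A)N^{-A-2},
\]
if $s$ is large in terms of $A$. Consequently $\|F\|_1\le C(A)N^{2-A}$, and the second term is at most $C(A)N^{c_*+2-2A}$. By \eqref{hest} and Lemma \ref{DN}, the third term is at most $CN^{-A-2}$, and the bracket is at most $CN^{2c_*+4s_*-2A}$.

Since $A\ge A_0$, the total is at most $C(A)N^{-A-2}\le N^{-A-1}$ for $N\ge N_*(A)$. It remains to note that $(A+\frac14)(1+\frac1{4A})\le A+1$.
\end{proof}

\subsection*{Proof of Theorem \ref{KAM}}

\emph{Construction.} Start from $U_0:=U^{[A_0]}$, $\om_0:=\om^{[A_0]}$ and $N_0:=\e^{-1}$. By Lemma \ref{Lind}, for small $\e$ we have
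\[
U_0=\Pi_{N_0}U_0,\qquad\|F(U_0,\om_0)\|_0\le N_0^{-A_0},\qquad N_0\ge N_*(A_0).
\]
Let $\tq_k(\xi):=(a,U_k-U^{[15]},\om_k-\om^{[15]})$. The last two components of $\tq_0$ are $O(\e^{15})$. Put $\gamma_k:=\gamma(1+2^{-k})$ and
\[
\mO_{-1}:=[\e^3,\e^2]^\nu,\qquad\mO_k:=\{\xi\in\mO_{k-1}:\tq_k(\xi)\in\mQ^{\gamma_k}\}.
\]
On $\mO_k$, Lemma \ref{step} with $(A,N)=(A_k,N_k)$ defines $U_{k+1}$, $\om_{k+1}$ and $N_{k+1}$. We then set
\[
A_{k+1}:=\begin{cases}A_k+\frac14&\text{if }N_{k+1}\ge N_*(A_k+\frac14),\\A_k&\text{otherwise.}\end{cases}
\]
By \eqref{incr} and the choice of $A_0$,
\begin{equation}\label{close}
\|U_{k+1}-U_k\|_\sigma+|\om_{k+1}-\om_k|\le N_k^{-\tau-20},\qquad N_k\ge4^k/\e .
\end{equation}
So the last two components of $\tq_{k+1}$ are still $O(\e^{15})$, uniformly in $k$. The hypotheses of Lemma \ref{step} therefore hold again on $\mO_{k+1}$.

\emph{Convergence.} Let $\mathcal C_\e:=\bigcap_k\mO_k$, a compact set. Since $N_k\to\infty$, the sequence $A_k$ cannot be eventually constant, so $A_k\to\infty$. By \eqref{incr}, for $\xi\in\mathcal C_\e$ the sequence $(U_k,\om_k)$ converges in every norm $\|\cdot\|_s$. The limit $(U,\om)$ solves $F(U,\om)=0$. The function $U$ is smooth and standing, and
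\[
\|U-u_1\|_\sigma+|\om-\bar\om|\le C\e^2 .
\]
By continuity of $\mu$, the limit of $\tq_k(\xi)$ lies in $\mQ^\gamma$. Hence $\om$ is Diophantine, and the solution is linearly stable by Proposition \ref{AI}(iii).

\emph{Measure.} Lemma \ref{meas} gives $|\mO_{-1}\setminus\mO_0|\le C\e^{2\nu+1}$. By \eqref{close}, ${\rm dist}(\tq_{k+1},\tq_k)\le N_k^{-\tau-6}$. For $\la\ell\ra\le N_k$ and $\la l\ra\le C_0\la\ell\ra$, the divisors at $\tq_k$ and at $\tq_{k+1}$ therefore differ by at most
\[
CN_k^{-\tau-5}\le(\gamma_k-\gamma_{k+1})\la\ell\ra^{-\tau}.
\]
Together with \eqref{large}, this shows that a point of $\mO_k\setminus\mO_{k+1}$ violates a condition with $\la\ell\ra>N_k$. Lemma \ref{meas} gives $|\mO_k\setminus\mO_{k+1}|\le C\e^{2\nu+1}/N_k$. Summing over $k$, and using $|[0,\e^2]^\nu\setminus\mO_{-1}|\le\nu\e^{2\nu+1}$, we obtain the measure estimate of Theorem \ref{main}.

Finally we discard the means and undo the rescaling, which gives $\tilde\om=\sqrt\kappa\,\om$. \qed

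\end{document}
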